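\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
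\DeclareMathOperator{\Hom}{Hom}

\title[The Burgess Bound in Every Rank]{The Burgess Bound for $GL(n)\times GL(n)$ and $GL(n)$ $L$-functions: Twists of Prime Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66 (Primary) 11F70, 11L05, 20C33 (Secondary)}
\keywords{Subconvexity, Rankin--Selberg $L$-functions, Period Integrals, Whittaker Functions, Gelfand--Graev Representation, Kloosterman Sheaves}

\begin{document}

\begin{abstract}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations of $GL(n)$ and $GL(m)$ over $\Q$, where $n\ge 3$ and $m$ divides $n$. We prove that
$L(1/2,\pi\times\pi'\otimes\chi)\ll (q^{mn})^{1/4-1/(4n^2)+\epsilon}$
for every non-trivial Dirichlet character $\chi$ of prime modulus $q$. In every rank, this saves $q^{1/4}$ over convexity for $GL(n)\times GL(n)$ and $q^{1/(4n)}$ for standard $L$-functions. No amplifier, self-duality or temperedness is used. The proof regroups the four factors of a squared Rankin--Selberg period. At the place $q$, the regrouping is diagonalized by the Gelfand--Graev representation, and its eigenvalues are estimated with Kloosterman sheaves.
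\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix a unitary cuspidal automorphic representation $\pi$ of $GL(n)$ over $\Q$, and let $\chi$ be a primitive Dirichlet character of large conductor $q$. The functional equation gives the convexity bound $L(1/2,\pi\otimes\chi)\ll q^{n/4+\epsilon}$. The \textbf{subconvexity problem for twists} asks by how much the exponent can be lowered. Prime conductors are a basic test for any method, since they offer no factorization to exploit.

In low rank there is a classical benchmark. Burgess \cite{Bu63} proved that $L(1/2,\chi)\ll q^{3/16+\epsilon}$, and this stood until the works of Conrey--Iwaniec \cite{CI00} and Petrow--Young \cite{PY20}. For $n=2$, convexity was broken by Duke--Friedlander--Iwaniec \cite{DFI93}. Bykovski\u{\i} \cite{By96} and Blomer--Harcos \cite{BH08} then reached the \textbf{Burgess bound}
\begin{equation}\label{burg2}
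L\left(\tfrac12,\pi\otimes\chi\right)\ \ll_{\pi,\epsilon}\ q^{\frac12-\frac18+\epsilon}.
\end{equation}

For self-dual forms on $GL(3)$, the positivity of central values leads to the exponent $5/8$; see Blomer \cite{Bl12b} and Ganguly--Humphries--Lin--Nunes \cite{GHLN24}. Munshi \cite{Mu15} was the first to treat forms of $SL_3(\Z)$ that are not self-dual when $q$ is prime. His exponent was lowered to $3/4-1/36$ by Holowinsky--Nelson \cite{HoN18} and to $3/4-1/32$ by Sharma \cite{Sh22}. Berta \cite{Be26} has extended the former exponent to number fields.

In general rank, Nelson \cite{Ne21} proved subconvexity for the twists by $|\cdot|^{it}$, with a saving of order $n^{-5}$ in the exponent of the analytic conductor. Non-archimedean versions of his method were developed by Marshall \cite{Ma23} and Hu--Nelson \cite{HN23, HN25}. They apply to characters whose conductor is a square. In \cite[\S1.2]{HN23}, prime conductors with $n\ge4$ are singled out as the essential case that remains. This leaves two questions: whether convexity can be broken in that case, and whether a bound of the quality of \eqref{burg2} persists in every rank.

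\subsection{Main Results}

We answer both questions in the affirmative, and we do so for a class of Rankin--Selberg $L$-functions. All $L$-functions are written without their archimedean factors.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $n\ge3$, and let $m\geq 1$ be a divisor of $n$;
\item $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $GL_n(\A_\Q)$ and $GL_m(\A_\Q)$ respectively;
\item $\chi$ be a non-trivial Dirichlet character modulo a prime $q$.
\end{itemize}
Then for any $t\in\R$ and $\epsilon>0$, we have
\begin{equation}\label{mainbd}
L\left(\tfrac12+it,\ \pi\times\pi'\otimes\chi\right)\ \ll_{\pi,\pi',t,\epsilon}\ q^{\frac{mn}{4}-\frac{m}{4n}+\epsilon}.
\end{equation}
\end{thm}

The two extreme cases $m=n$ and $m=1$ read as follows.

\begin{cor}\label{maincor}
Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $GL_n(\A_\Q)$ with $n\ge3$, and let $\chi$ be as above. Then
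\[
L\left(\tfrac12,\pi\times\pi'\otimes\chi\right)\ \ll_{\pi,\pi',\epsilon}\ q^{\frac{n^2}{4}-\frac14+\epsilon}
\qquad\text{and}\qquad
L\left(\tfrac12,\pi\otimes\chi\right)\ \ll_{\pi,\epsilon}\ q^{\frac n4-\frac1{4n}+\epsilon}.
\]
\end{cor}

At $n=2$ the second exponent is that of \eqref{burg2}, which explains our title. For $n=3$ it equals $2/3$, to be compared with the exponent $23/32$ of \cite{Sh22}. For $n=4$ and $n=5$ it equals $15/16$ and $6/5$. The first bound saves the same power of $q$ in every rank. The levels and archimedean components of $\pi,\pi'$ are arbitrary, and $\chi$ may be quadratic.

The saving comes from the following estimate over the finite field $\F_q$. For irreducible generic representations $\tau$ of $GL_n(\F_q)$ and $\rho$ of $GL_{n-1}(\F_q)$, let $\gamma_\tau(\rho)$ be the gamma factor defined in \eqref{gammadef}. Let $\St$ be the Steinberg representation of $GL_n(\F_q)$.

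\begin{thm}\label{weight}
Let $\kappa$ be a non-trivial character of $\F_q^\times$, and put $\tau_1=\St\otimes(\kappa\circ\det)$ and $\tau_2=\St$. Then for \textbf{every} irreducible generic representation $\tau$ of $GL_n(\F_q)$, we have
\begin{equation}\label{Lambda}
\Lambda(\tau)\ :=\ \frac{\sum_\rho \dim\rho\cdot\gamma_\tau(\rho)\,\gamma_{\tau_2}(\rho)\,\overline{\gamma_{\tau_1}(\rho)}^{\,2}}{\sum_\rho\dim\rho}\ \ll_n\ q^{-\frac{n-1}{2}},
\end{equation}
where $\rho$ runs over the irreducible generic representations of $GL_{n-1}(\F_q)$.
\end{thm}

\section{Outline}

Section \ref{features} places the method among earlier ones, and Section \ref{sketch} explains the exponent informally. Section \ref{prelim} states the results that we quote.

Sections \ref{basic} and \ref{dualwt} take place over $\F_q$. The former proves the basic identity (Proposition \ref{recip}). The latter proves Theorem \ref{weight} and deduces the inequality needed later (Corollary \ref{keyineq}). In Section \ref{spectral} we construct a period that represents our $L$-functions. It is estimated in Section \ref{period}, and Theorem \ref{main} is deduced in Section \ref{conclusion}.

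\section{Technical Features of the Method}\label{features}

\subsection{Period Reciprocity}

Let $\varphi$ be a cusp form on $GL(n)$ and let $\Eis$ be a mirabolic Eisenstein series. The norm $\|\varphi\cdot\Eis\|^2$ expands into a second moment of $GL(n)\times GL(n)$ $L$-functions. For $n=2$, regrouping the four factors of such a norm is a well-established source of reciprocity laws and subconvex bounds; see Bernstein--Reznikov \cite{BR10}, Michel--Venkatesh \cite{MV10} and Blomer--Jana--Nelson \cite{BJN23}. In higher rank, Blomer \cite{Bl12a}, Jana \cite{Ja22} and Dobrowolski--Jana--Nunes \cite{DJN26} studied the grouping $\langle|\varphi|^2,|\Eis|^2\rangle$.

We use the remaining grouping, which interchanges the two Eisenstein series. We carry it out at each point of the automorphic quotient, inside finite-dimensional representations of $GL_n(\F_q)$. There it is a partial transposition applied to a pure tensor, the operation behind the separability test of Peres \cite{Pe96}. No second automorphic spectral expansion is needed, and nothing has to be regularized. The cusps are controlled by Eisenstein series in their range of absolute convergence, as in \cite{Bl12a}.

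\subsection{Comparisons with the Amplification Method}

The works \cite{Ne21, Ma23, HN23, HN25} use periods of type $GL(n)\times GL(n-1)$ or their unitary analogues. The underlying moment recovers convexity, and an amplifier supplies the saving. We borrow from \cite{MV10, Ne21} the use of an Eisenstein series to produce a power of the $L$-function in question. In place of microlocalized vectors, we use the whole Steinberg representation. In place of amplification, we use square-root cancellation in the $(n-1)$-dimensional sum \eqref{Lambda}.

\subsection{Scope}

The primality of $q$ is used in Section \ref{period}, where certain degenerate terms are discarded because their relative size is $q^{-1/2}$. We make no claim for composite conductors. We also do not track the dependence of \eqref{mainbd} on $\pi$, $\pi'$ and $t$.

\section{Informal Sketch}\label{sketch}

This section is heuristic and is not used in the proofs. Take $m=n$, and put $d=\dim\St=q^{n(n-1)/2}$.

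\subsection{The spectral side}
The twisted representation contains a vector-valued cusp form $F$ with values in $\tau_1$ and mean square about $d$. To each non-zero row vector $v$ modulo $q$, the Kirillov model attaches an operator $U_v:\tau_1\to\tau_2$ which is nearly unitary. Rankin--Selberg theory and the Cauchy--Schwarz inequality give
\begin{equation}\label{heur}
\left|L\left(\tfrac12,\pi\times\pi'\otimes\chi\right)\right|^2\ \lesssim\ q^{-n/2}\int_{SL_n(\Z)\backslash SL_n(\R)}\Big\|\sum_{v\in\Z^n,\ |vg|\le\sqrt q}U_vF(g)\Big\|^2\,dg.
\end{equation}
There are about $q^{n/2}$ vectors $v$. The triangle inequality thus gives $dq^{n/2}=q^{n^2/2}$, which is the convexity bound.

\subsection{The dual side}
Apply Poisson summation to one of the two sums in \eqref{heur}. This replaces $U_v$ by similar operators $V_w$ indexed by column vectors. We obtain a bilinear form with kernel $\langle U_vF,V_wF\rangle$. The kernel is homogeneous in $v$ and in $w$, so it is a square matrix of size about $q^{n-1}$ indexed by projective spaces.

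Now attach the coefficient of $w$ to the \emph{first} copy of $F$, and the coefficient of $v$ to the \emph{second}. Apart from degenerate terms, the form becomes a matrix coefficient of an equivariant operator on the Gelfand--Graev representation. Its eigenvalues are $q^{n-1}\Lambda(\tau)\ll q^{(n-1)/2}$. A ball of radius $\sqrt q$ maps almost injectively to projective space modulo $q$. Hence \eqref{heur} is $\lesssim dq^{(n-1)/2}=q^{(n^2-1)/2}$.

\section{Preliminaries}\label{prelim}

\subsection{Notations and Conventions}

Write $G=GL_n$, and let $N$ be its upper triangular unipotent subgroup. The letters $x,v$ denote row vectors and $y,w$ denote column vectors. The standard row vectors are $e_1,\dots,e_n$. Let $P$ be the stabilizer of $e_n$, let $P'$ be the stabilizer of ${}^te_n$, and put $M=P\cap P'\cong GL_{n-1}$ and $N_M=N\cap M$. Additive characters are extended to $N$ through the sum of the superdiagonal entries. Inner products are linear in the first variable, and $e(z)=e^{2\pi iz}$. We put
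\[
d:=q^{n(n-1)/2},\qquad D:=\prod_{i=1}^{n-1}(q^i-1),\qquad\text{so that}\qquad D\asymp d\quad\text{and}\quad 0< d-D\ll d/q.
\]
Implied constants may depend on $n,\pi,\pi',t,\epsilon$, but never on $q$ or $\chi$. The value of $\epsilon$ may change from line to line. In proving Theorem \ref{main} we may assume that $q$ is large.

\subsection{Whittaker Models over Finite Fields}\label{finwhit}

In Sections \ref{finwhit}, \ref{gauss}, \ref{basic} and \ref{dualwt}, all groups are taken over $k=\F_q$, and $\psi(z)=e(z/q)$.

Let $\cG=\Ind_N^G\psi$ be the Gelfand--Graev representation, with $\|f\|_\cG^2=\sum_{N\backslash G}|f|^2$. Let $\cH=\Ind_{N_M}^M\psi$ be its analogue for $M$, which has dimension $D$. Each of them contains every irreducible generic representation exactly once \cite{Ge70}. Put $w_*=\left(\begin{smallmatrix}&1\\ I_{n-1}&\end{smallmatrix}\right)$, so that $w_*\,{}^te_n={}^te_1$. Define $R,R':\cG\to\cH$ by
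\[
(Rf)(\mu)=f(\mu),\qquad (R'f)(\mu)=f(w_*\mu)\qquad(\mu\in M).
\]
Restriction to $M$ identifies $\cH$ with $\Ind_N^P\psi$, and also with the representation of $P'$ induced from the conjugate character of $w_*^{-1}Nw_*$. Both are irreducible \cite{Ge70}, and $R,R'$ are equivariant for $P,P'$ respectively. Writing $gf$ for a right translate, we have
\begin{equation}\label{Gnorm}
\|f\|_\cG^2=\sum_{g\in P\backslash G}\|R(gf)\|^2=\sum_{g\in P'\backslash G}\|R'(gf)\|^2.
\end{equation}

Let $\tau\subset\cG$ be irreducible. Its Bessel function $J_\tau$ is the $(N,\psi)$-eigenvector with $J_\tau(1)=1$. We give $\tau$ the invariant inner product for which $\|J_\tau\|=1$. Then $f(1)=\langle f,J_\tau\rangle$ for $f\in\tau$. Let $R_\tau,R'_\tau$ be the restrictions of $R,R'$ to $\tau$, and let $\delta\in\cH$ be the unit vector that represents evaluation at $1$. The vectors $R_\tau^*\delta=J_\tau$ and $(R'_\tau)^*\delta=w_*^{-1}J_\tau$ have norm one. Schur's lemma therefore gives
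\begin{equation}\label{coiso}
R_\tau R_\tau^*=R'_\tau(R'_\tau)^*=\mathrm{id}_\cH.
\end{equation}
Thus $C_\tau:=R'_\tau R_\tau^*$ is a contraction of $\cH$ which commutes with $M$. It acts on each irreducible $\rho\subset\cH$ by a scalar $\gamma_\tau(\rho)$. Pairing $C_\tau\delta=R'J_\tau$ with $J_\rho$, we find that
\begin{equation}\label{gammadef}
\gamma_\tau(\rho)=\sum_{\mu\in N_M\backslash M}J_\tau(w_*\mu)\,\overline{J_\rho(\mu)}.
\end{equation}
This is the gamma factor $\gamma(\tau\times\rho^\vee,\psi)$ of \cite{Ze23}.

\subsection{Gauss Sums and Kloosterman Sheaves}\label{gauss}

Let $k_e$ be the extension of $k$ of degree $e$. Cuspidal representations $c$ of $GL_e(k)$ correspond to Frobenius orbits of size $e$ of characters of $k_e^\times$. Such characters are called \emph{regular}, and we write $\deg c=e$. An irreducible generic representation is determined by its cuspidal support, which can be any multiset of cuspidal representations of the right total degree.

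Suppose that the cuspidal support of $\tau$ is given by regular characters $\alpha_i$ of $k_{n_i}^\times$. Put $A=\prod_ik_{n_i}$ and $\alpha=\prod_i\alpha_i$. For any character $\theta$ of $k_e^\times$, define
\[
g_\tau(\theta)=q^{-ne/2}\sum_{z\in(A\otimes k_e)^\times}\alpha^{-1}\big(\Nm_{A\otimes k_e/A}\,z\big)\ \theta\big(\Nm_{A\otimes k_e/k_e}\,z\big)\ \psi\big(\tr_{A\otimes k_e/k}z\big).
\]
This is a product of normalized Gauss sums, so $|g_\tau(\theta)|\le1$.

\begin{prop}\label{zel}
Let $\rho\subset\cH$ be irreducible. Let $c$ occur $m_c$ times in its cuspidal support, and let $\theta_c$ be a regular character attached to $c$. Put $q_c=q^{\deg c}$. Then
\[
\frac{\dim\rho}{D}=\prod_c\frac{q_c^{m_c(m_c-1)/2}}{\prod_{i=1}^{m_c}(q_c^i-1)}
\qquad\text{and}\qquad
\gamma_\tau(\rho)=\prod_c\Big(\pm\theta_c(-1)^{n-1}g_\tau(\theta_c)\Big)^{m_c},
\]
where each sign depends only on $\deg c$ and the $n_i$.
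\end{prop}

\begin{proof}
See Zelingher \cite[\S2]{Ze23}. The second formula holds for all generic pairs. It combines the multiplicativity theorem and the Bessel function formula of Soudry--Zelingher \cite{SZ23} with the cuspidal case due to Ye--Zelingher \cite{YZ21}.
\end{proof}

\begin{prop}\label{katz}
Let $B$ be an \'etale $k_e$-algebra of degree $l$, and let $\nu$ be a character of $B^\times$. Then
\[
\Kl_{B,\nu}(z):=\sum_{\Nm_{B/k_e}z'=z}\nu(z')\,\psi(\tr_{B/k}z')\qquad(z\in k_e^\times)
\]
is, up to sign, the trace function of a lisse sheaf on $\mathbb G_m$ of rank $l$ which is pure of weight $l-1$. All of its slopes at $\infty$ equal $1/l$, so it is geometrically irreducible. It is tame at $0$. The characters of its local monodromy at $0$ are the $l$ components of $\nu$ over a field that splits $B$.
\end{prop}

\begin{proof}
See Katz \cite[\S\S4.1, 7.4, 8.8]{Ka88}.
\end{proof}

\subsection{Rankin--Selberg Integrals}\label{RSsec}

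We refer to \cite{JS81, Co04} for this subsection. Let $[G]=G(\Q)\backslash G(\A)^1$. All automorphic forms are invariant under the central subgroup $\R_{>0}$. Let $\prod_p\psi_p$ be the standard character of $\Q\backslash\A$, normalized so that $\psi_q(z/q)=e(z/q)$ for $z\in\Z$. Here $p$ runs over all places. At finite places, the groups of integral points have volume one.

For a Schwartz--Bruhat function $\Phi=\otimes_p\Phi_p$ on $\A^n$, put
\[
\Eis(g,\Phi,s)=\int_0^\infty\sum_{v\in\Q^n-\{0\}}\Phi(X^{-1}vg)\,X^{-ns}\,\frac{dX}{X}\qquad(\re s>1),
\]
where $X$ acts at $\infty$. Let $\varphi$ be a cusp form and let $E$ be an automorphic form, with Whittaker coefficients $\otimes W_p$ and $\otimes W'_p$. For a suitable measure on $[G]$ and for $\re s\gg1$, we have
\begin{equation}\label{unfold}
\int_{[G]}E\,\overline\varphi\ \Eis(\cdot,\Phi,s)=\prod_p\Psi_p(s,W'_p,W_p,\Phi_p),
\end{equation}
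where
\[
\Psi_p(s,W',W,\Phi):=\int_{N(\Q_p)\backslash G(\Q_p)}W'(g)\,\overline{W(g)}\,\Phi(e_ng)\,|\det g|^s\,dg.
\]
The local integrals continue meromorphically in $s$, and they equal the local $L$-factors for normalized unramified data. If $E=\varphi$ lies in a unitary cuspidal representation, then \eqref{unfold} converges absolutely for $\re s>1$.

Let $\Pi$ be an irreducible unitary generic representation of $G(\Q_q)$. We give its Whittaker model $\cW(\Pi)$ the norm
\[
\|W\|^2=\int_{N_M(\Q_q)\backslash M(\Q_q)}|W(\mu)|^2\,d\mu.
\]
By Bernstein's theorem \cite{Be84}, this norm is $G(\Q_q)$-invariant.

\section{Basic Identity for the Dual Side}\label{basic}

Let $\kappa,\tau_1,\tau_2$ be as in Theorem \ref{weight}, and put $\omega=\kappa^n$. We abbreviate $R_{\tau_i},R'_{\tau_i},C_{\tau_i}$ to $R_i,R'_i,C_i$.

\begin{defi}
For $g\in G$, $x=e_ng$ and $y=g^{-1}\,{}^te_n$, define operators $\tau_1\to\tau_2$ by
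\[
U_x=\tau_2(g)^{-1}R_2^*R_1\,\tau_1(g),\qquad V_y=\tau_2(g)^{-1}(R'_2)^*R'_1\,\tau_1(g).
\]
Put $U_0=V_0=0$, $Q_x=U_x^*U_x$ and $Q'_y=V_y^*V_y$.
\end{defi}

These operators depend only on $x$ and on $y$ respectively. By \eqref{coiso}, $U_x$ and $V_y$ are partial isometries of rank $D$ for $x,y\neq0$. Hence $Q_x$ and $Q'_y$ are orthogonal projections of corank $d-D$. For $z\in k^\times$, we have
\begin{equation}\label{homog}
U_{zx}=\omega(z)U_x,\qquad V_{zy}=\omega(z)^{-1}V_y,\qquad Q_{zx}=Q_x,\qquad Q'_{zy}=Q'_y.
\end{equation}

The next lemma is a form of the local functional equation for $GL(n)\times GL(n)$. For a function $b$ on $k^n$, put $\widehat b(y)=q^{-n/2}\sum_xb(x)\psi(-xy)$.

\begin{lem}\label{FE}
The spaces $\Hom_P(\tau_1,\tau_2)$ and $\Hom_{P'}(\tau_1,\tau_2)$ are one-dimensional. There is a constant $c_\kappa$ with $|c_\kappa|=1$ such that, for every $b$,
\[
\sum_xb(x)\,U_x=c_\kappa\sum_y\widehat b(y)\,V_y.
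\]
\end{lem}

\begin{proof}
The representation $\St$ occurs in the functions on complete flags. By Mackey theory, $\dim\Hom_P(\tau_1,\tau_2)$ is therefore at most the number of $G$-orbits of triples (flag, flag, non-zero vector) on whose stabilizers $\kappa\circ\det$ is trivial.

Given a triple, choose a basis adapted to both flags. If a coordinate of the vector vanishes, then the dilations of the corresponding basis vector fix the triple, and $\kappa\circ\det$ is non-trivial on them. If the flags are not opposite, then their common stabilizer contains a root subgroup, and we can use it to make a coordinate vanish. The remaining triples have opposite flags and no vanishing coordinate, and they form a single orbit. Thus $U_{e_n}$ spans $\Hom_P(\tau_1,\tau_2)$. The argument for $P'$ is the same.

Put $\widetilde U_y=q^{-n/2}\sum_x\psi(xy)U_x$. Then $\sum_xb(x)U_x=\sum_y\widehat b(y)\widetilde U_y$ and $\widetilde U_{g^{-1}y}=\tau_2(g)^{-1}\widetilde U_y\tau_1(g)$. Since $\tau_1\not\cong\tau_2$, we have $\widetilde U_0=0$. By the first assertion, $\widetilde U_y=c_\kappa V_y$ for all $y$, with $c_\kappa$ independent of $y$. Parseval's identity for the Hilbert--Schmidt norm gives $|c_\kappa|=1$.
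\end{proof}

For $a\in\tau_1$ and $x,y\ne0$, define the kernel
\[
\cK_a(x,y)=\big\langle U_xQ'_ya,\ V_yQ_xa\big\rangle.
\]
Recall that $a$ is a function on $G$.

\begin{prop}\label{recip}
Let $u$ and $u'$ be functions on non-zero rows and non-zero columns respectively. Define $f_1,f_2\in\cG$ by
\[
f_1(g)=\overline{u'(g^{-1}\,{}^te_1)}\ a(g),\qquad f_2(g)=\overline{u(e_ng)}\ a(g),
\]
and let $f_{1,\tau},f_{2,\tau}$ be their components in $\tau\subset\cG$. Then
\begin{equation}\label{recipid}
\sum_{xy=1}u(x)\,\overline{u'(y)}\ \cK_a(x,y)=q^{n-1}\sum_\tau\Lambda(\tau)\,\langle f_{1,\tau},f_{2,\tau}\rangle_\cG.
\end{equation}
Moreover, $\|f_1\|_\cG\le\|u'\|_2\|a\|$ and $\|f_2\|_\cG\le\|u\|_2\|a\|$.
\end{prop}

\begin{proof}
The functions $f_1,f_2$ lie in $\cG$ because $N$ fixes ${}^te_1$ and $e_n$. The map $g\mapsto(x,y)=(e_ng,\ g^{-1}\,{}^te_n)$ identifies $M\backslash G$ with the quadric $xy=1$. We have
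\[
R'(gf_1)=\overline{u'(y)}\,R'_1(ga),\qquad R(gf_2)=\overline{u(x)}\,R_1(ga).
\]
Together with \eqref{Gnorm} and \eqref{coiso}, this gives the last assertion.

From the definitions,
\begin{align*}
\cK_a(x,y)&=\big\langle R_2^*R_1(R'_1)^*R'_1(ga),\ (R'_2)^*R'_1R_1^*R_1(ga)\big\rangle\\
&=\big\langle C_2C_1^*R'_1(ga),\ C_1R_1(ga)\big\rangle.
\end{align*}
Put $\Gamma=C_1^*C_2C_1^*$. The left side of \eqref{recipid} is then
\begin{equation}\label{form}
\sum_{g\in M\backslash G}\big\langle\Gamma R'(gf_1),\ R(gf_2)\big\rangle.
\end{equation}
As a function of arbitrary $f_1,f_2\in\cG$, this is a $G$-invariant sesquilinear form. Since $\cG$ is multiplicity-free, distinct constituents are orthogonal for it.

On a constituent $\tau$, Schur's lemma shows that \eqref{form} is the inner product of $\tau$ multiplied by
\[
\frac{[G:M]}{\dim\tau}\,\tr(R_\tau^*\Gamma R'_\tau)=\frac{[G:M]}{\dim\tau}\,\tr(\Gamma C_\tau).
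\]
Likewise, by \eqref{Gnorm} and \eqref{coiso}, $\langle\cdot,\cdot\rangle_\cG$ is the inner product of $\tau$ multiplied by $[G:P]\,D/\dim\tau$. The ratio of the two constants is $[P:M]\tr(\Gamma C_\tau)/D$. Finally, $[P:M]=q^{n-1}$ and $\tr(\Gamma C_\tau)=D\,\Lambda(\tau)$.
\end{proof}

\section{Estimation of the Dual Weight (Proof of Theorem \ref{weight})}\label{dualwt}

For a character $\theta$ of $k_e^\times$, put
\[
\phi(\theta)=\pm\,g_\tau(\theta)\,g_{\tau_2}(\theta)\,\overline{g_{\tau_1}(\theta)}^{\,2}.
\]
The sign is the product of the four signs from Proposition \ref{zel}, so it depends on $\theta$ only through $e$. We have $|\phi(\theta)|\le1$. The four factors $\theta_c(-1)^{n-1}$ cancel, and hence the product of gamma factors in \eqref{Lambda} equals $\prod_c\phi(\theta_c)^{m_c}$.

\subsection{Step 1: One Cuspidal Factor}

We claim that
\begin{equation}\label{onecusp}
\sum_{\deg c=e}\phi(\theta_c)\ \ll\ q^{e/2}\qquad(1\le e\le n-1).
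\end{equation}
Only $O(q^{e/2})$ characters of $k_e^\times$ fail to be regular. So it suffices to bound the sum of $\phi(\theta)$ over all $\theta$.

The cuspidal supports of $\tau_2$ and $\tau_1$ consist of $n$ copies of $1$ and of $\kappa$ respectively. Grouping terms according to their norms to $k_e$, we obtain
\[
g_\tau(\theta)\,g_{\tau_2}(\theta)=q^{-ne}\sum_{z\in k_e^\times}\Kl_1(z)\theta(z),\qquad
g_{\tau_1}(\theta)^2=q^{-ne}\sum_{z\in k_e^\times}\Kl_2(z)\theta(z).
\]
Here $\Kl_1$ and $\Kl_2$ are sums as in Proposition \ref{katz}, with $l=2n$. The first is attached to $(A\otimes k_e)\times k_e^n$ and a character which is trivial on the last $n$ factors. The second is attached to $k_e^{2n}$ and the character whose components all equal $\kappa^{-1}\circ\Nm_{k_e/k}$. By orthogonality,
\[
\sum_\theta\phi(\theta)=\pm\,(q^e-1)\,q^{-2ne}\sum_{z\in k_e^\times}\Kl_1(z)\,\overline{\Kl_2(z)}.
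\]

Let $\mathcal F_1,\mathcal F_2$ be the two sheaves. The trivial character occurs in the local monodromy of $\mathcal F_1$ at $0$. It does not occur in that of $\mathcal F_2$, because $\kappa\ne1$. The two sheaves are therefore geometrically non-isomorphic, \emph{whatever $\tau$ is}. Both are geometrically irreducible, so $\mathcal F_1\otimes\mathcal F_2^\vee$ has compactly supported cohomology only in degree one.

This tensor product has rank $4n^2$, is tame at $0$, and has slopes at most $1/(2n)$ at $\infty$. By the Euler--Poincar\'e formula, $\dim H^1_c\le2n$. Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De80} bounds the sum over $z$ by $2n\,q^{e(2n-1)+e/2}$. This proves \eqref{onecusp}.

\subsection{Step 2: The Generating Series}

We pass from cuspidal to generic $\rho$ by an exponential generating series. A similar computation appears in Zelingher's evaluation of Bessel functions \cite{Ze23}. Euler's identity reads
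\[
\sum_{j\ge0}\frac{q_c^{j(j-1)/2}\,z^j}{\prod_{i=1}^j(q_c^i-1)}=\exp\Big(\sum_{l\ge1}\frac{z^l}{l\,(q_c^l-1)}\Big).
\]
Take $z=\phi(\theta_c)T^{\deg c}$ and multiply over all $c$. By Proposition \ref{zel}, $\Lambda(\tau)$ is the coefficient of $T^{n-1}$ in
\[
\exp\Big(\sum_{j\ge1}A_jT^j\Big),\qquad\text{where}\qquad A_j=\frac1{q^j-1}\sum_{le=j}\frac1l\sum_{\deg c=e}\phi(\theta_c)^l.
\]
Let $j\le n-1$. For $l=1$, the innermost sum is $O(q^{j/2})$ by \eqref{onecusp}. For $l\ge2$, it has at most $q^e\le q^{j/2}$ terms. Hence $A_j\ll q^{-j/2}$, and so $\Lambda(\tau)\ll q^{-(n-1)/2}$. This proves Theorem \ref{weight}. \qed

\subsection{An Inequality for Sums of the Operators $U_x$}

For a function $b$ on $k^n$, put
\[
\cC(b)=\sum_{x\in k^n}\sum_{z\in k^\times}|b(x)\,b(zx)|.
\]

\begin{cor}\label{keyineq}
For any function $b$ on $k^n$ and any $a\in\tau_1$, we have
\begin{align*}
\Big\|\sum_xb(x)U_xa\Big\|^2\ \ll_n\ &q^{\frac{n-1}2}\min\big\{\cC(b),\cC(\widehat b)\big\}\,\|a\|^2+\sum_{\substack{x,y\ne0\\ xy=0}}|b(x)\widehat b(y)|\,\|a\|^2\\
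&+\sum_{x,y\ne0}|b(x)\widehat b(y)|\,\|a\|\,\big(\|a-Q_xa\|+\|a-Q'_ya\|\big).
\end{align*}
\end{cor}

\begin{proof}
By Lemma \ref{FE}, the left side equals
\[
\overline{c_\kappa}\sum_{x,y\ne0}b(x)\,\overline{\widehat b(y)}\ \langle U_xa,V_ya\rangle.
\]
We estimate the terms with $xy=0$ trivially. In the other terms we replace $\langle U_xa,V_ya\rangle$ by $\cK_a(x,y)$. These two steps account for the last two sums in the statement.

Now put
\[
u(x)=\sum_{z\in k^\times}\omega(z)\,b(zx),\qquad u'(y)=\sum_{z\in k^\times}\overline{\omega(z)}\ \widehat b(zy).
\]
By \eqref{homog}, $\cK_a(zx,z'y)=\omega(zz')\cK_a(x,y)$. Each pair with non-zero product has exactly $q-1$ expressions $(zx,z'y)$ with $xy=1$. Hence
\[
\sum_{xy\ne0}b(x)\,\overline{\widehat b(y)}\ \cK_a(x,y)=\frac1{q-1}\sum_{xy=1}u(x)\,\overline{u'(y)}\ \cK_a(x,y).
\]
By Proposition \ref{recip} and Theorem \ref{weight}, this is $\ll(q-1)^{-1}q^{(n-1)/2}\|u\|_2\|u'\|_2\|a\|^2$. As functions on all of $k^n$ we have $u'=\widehat u$. Therefore
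\[
\|u\|_2^2=\|u'\|_2^2\le(q-1)\min\big\{\cC(b),\cC(\widehat b)\big\},
\]
and the result follows.
\end{proof}

\section{Calculation on the Spectral Side}\label{spectral}

After a shift of $t$, we may assume that the central characters of $\pi$ and $\pi'$ are trivial on $\R_{>0}$. Let $S$ consist of $\infty$ and the primes at which $\pi$ or $\pi'$ ramifies, and assume that $q\notin S$. Regard $\chi$ as a Hecke character $\otimes_p\chi_p$. From now on, $\kappa$ is the non-trivial character of $k^\times$ obtained by restricting $\chi_q^{-1}$ to $\Z_q^\times$. Put $r=n/m$.

\subsection{The Local Integral at $q$}

Let $K=G(\Z_q)$, and let $K(q)$ be the kernel of $K\to G(k)$. For $x\in k^n-\{0\}$, let $\Phi_x$ be the characteristic function of $x+q\Z_q^n$.

Let $\Pi_1^\circ$ and $\Pi_2$ be irreducible unitary generic unramified representations of $G(\Q_q)$, and put $\Pi_1=\Pi_1^\circ\otimes\chi_q^{-1}$. Each of them is a full principal series. Hence $\tau_i$ occurs exactly once in $\Pi_i^{K(q)}$.

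\begin{lem}\label{local}
\
\begin{enumerate}
\item Let $W$ be a $K(q)$-fixed Whittaker function of an irreducible unitary generic representation, and let $\sigma\ge1$. Then
\[
\Psi_q(\sigma,W,W,\Phi_x)\le\frac{d^{\sigma-1}}{q^n-1}\,\|W\|^2.
\]
\item There are isometric $K$-embeddings $\iota_i:\tau_i\to\cW(\Pi_i)$, each depending only on $\Pi_i$, such that for $a\in\tau_1$, $a'\in\tau_2$ and $\re s\ge1$,
\[
\Psi_q\big(s,\iota_2(a'),\iota_1(a),\Phi_x\big)=\frac{d^{s-1}}{q^n-1}\,\langle a',U_xa\rangle.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put
\[
B_s(W',W)=\int_{N_M(\Q_q)\backslash M(\Q_q)}W'(\mu)\,\overline{W(\mu)}\,|\det\mu|^{s-1}\,d\mu.
\]
This form is invariant under $P(\Z_q)$. Let $W,W'$ be $K(q)$-fixed, and choose $g_x\in K$ with $e_ng_x\equiv x\pmod q$. The Iwasawa decomposition gives
\begin{equation}\label{iwa}
\Psi_q(s,W',W,\Phi_x)=(q^n-1)^{-1}B_s(g_xW',g_xW).
\end{equation}
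A $K(q)$-fixed Whittaker function vanishes on $\diag(z_1,\dots,z_n)K$ unless $|z_i/z_{i+1}|\le q$ for all $i$. Thus $|\det\mu|\le d$ on its support in $M(\Q_q)$. This proves (1), as well as the convergence of $B_s$ for $\re s\ge1$.

For (2), take any isometric embedding $\iota_i$, and put
\[
z_q=\diag(q^{1-n},\dots,q^{-1},1),\qquad W^\flat(g)=\iota_i(J_{\tau_i})(z_qg).
\]
Then $W^\flat$ transforms by $\psi^\flat:=\psi_q(\cdot/q)$ under $N(\Q_q)$ on the left and under $N(\Z_q)$ on the right. It is also right $K(q)$-invariant.

Suppose that $W^\flat(\diag(\mu,I_{n-j}))\ne0$, where $\mu\in GL_j(\Q_q)$ and $1\le j\le n-1$. Translate on the right by the elements of $N(\Z_q)$ supported in column $j+1$. This gives $\psi^\flat(e_j\mu y)=\psi^\flat(e_jy)$ for all $y\in\Z_q^j$. Hence the last row of $\mu$ lies in $e_j+q\Z_q^j$, and so $\mu\in N(\Q_q)\,GL_{j-1}(\Q_q)\,K(q)$. By descending induction on $j$, the restriction of $\iota_i(J_{\tau_i})$ to $P(\Q_q)$ is supported on $N(\Q_q)\,z_q\,K(q)$.

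This restriction has norm one, and it is determined by its value at $z_q$. We multiply $\iota_i$ by a scalar of modulus one to make that value positive. The restrictions for $i=1$ and $i=2$ then coincide. Since $|\det z_q|=d$, we obtain
\[
B_s\big(\iota_2(J_{\tau_2}),\iota_1(J_{\tau_1})\big)=d^{s-1}.
\]
By Lemma \ref{FE}, $B_s(\iota_2(a'),\iota_1(a))$ is a constant multiple of $\langle a',U_{e_n}a\rangle$. As $U_{e_n}J_{\tau_1}=J_{\tau_2}$, the constant is $d^{s-1}$. Now (2) follows from \eqref{iwa}.
\end{proof}

\subsection{The Global Test Vectors}\label{test}

Let $\lambda=(\lambda_1,\dots,\lambda_r)\in(i\R)^r$ with $\sum\lambda_j=0$. Let $I(\lambda)$ be the representation of $G(\A)$ unitarily induced from $\pi'|\det|^{\lambda_1}\otimes\dots\otimes\pi'|\det|^{\lambda_r}$. Its local components are irreducible, unitary and generic. For a flat section $\xi$, finite under the maximal compact subgroup, let $E(\xi,\lambda)$ be the Eisenstein series. Langlands' spectral theory \cite[VI.2]{MW95} gives Bessel's inequality
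\begin{equation}\label{bessel}
\int\Big|\int_{[G]}f\cdot E(\xi,\lambda)\Big|^2\,|d\lambda|\ \ll\ \|f\|_{L^2([G])}^2\,\|\xi\|^2
\end{equation}
for rapidly decaying $f$. When $r=1$, $E(\xi,0)$ is the cusp form $\xi\in\pi'$, and there is no integration over $\lambda$.

Fix $\xi^\circ=\otimes\xi_p^\circ$, with normalized spherical components outside $S$. By \cite[Chapter 7]{Sh10}, the Whittaker coefficient of $E(\xi^\circ,\lambda)$ is
\begin{equation}\label{shah}
\prod_{i<j}L^S(1+\lambda_i-\lambda_j,\pi'\times\widetilde{\pi}')^{-1}\cdot\bigotimes_pW'_{p,\lambda}.
\end{equation}
Here $W'_{p,\lambda}$ is the normalized spherical Whittaker function for $p\notin S$. For $p\in S$ it is the Jacquet integral of $\xi_p^\circ$, which is analytic in $\lambda$.

We now choose the sections $\xi^\circ_p$, vectors $W_p\in\cW(\widetilde\pi_p)$ and functions $\Phi_p$ for $p\ne q$. Write $W_p^\chi=W_p\cdot(\chi_p^{-1}\circ\det)$.
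\begin{itemize}
\item For $p\notin S\cup\{q\}$, all data are normalized and unramified.
\item For finite $p\in S$, choose $\xi_p^\circ$ with $W'_{p,0}(1)\ne0$. It is fixed by a principal congruence subgroup $K_p'$. By the theory of the Kirillov model, we can choose $W_p$ with $W_p(1)=1$ whose restriction to $P(\Q_p)$ is supported on $N(\Q_p)K'_p$ and is right invariant under $P(\Q_p)\cap K'_p$. Let $\Phi_p$ be the characteristic function of a sufficiently small ball around $e_n$. Since $\chi_p$ is unramified, $\Psi_p(s,W'_{p,\lambda},W_p^\chi,\Phi_p)$ is a fixed positive multiple of $W'_{p,\lambda}(1)$.
\item At $\infty$, fix a large real number $s_1$. Choose $O(n)$-finite vectors and a Schwartz function such that $\Psi_\infty(s_1,W'_{\infty,0},W_\infty^\chi,\Phi_\infty)\ne0$.
\end{itemize}
The choices in $S$ depend on $\chi$ only through $\chi_\infty\in\{1,\mathrm{sgn}\}$. We treat the two parities separately and regard these choices as fixed. Put
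\[
Z(s,\lambda)=\prod_{i<j}L^S(1+\lambda_i-\lambda_j,\pi'\times\widetilde{\pi}')^{-1}\cdot\prod_{p\in S}\Psi_p(s,W'_{p,\lambda},W_p^\chi,\Phi_p).
\]
This function is independent of $q$, and it is meromorphic in $s$. The local integrals at $s_1$ are continuous in $\lambda$. So there is $0<\delta_0\le1$ such that $Z(s_1,\lambda)\ne0$ whenever the $\lambda_j$ are distinct and $|\lambda_j|\le\delta_0$. By Fubini's theorem,
\begin{equation}\label{nonzero}
Z(s,\lambda)\ne0\quad\text{for almost all $(s,\lambda)$ with $\re s=\tfrac12$ and $\max_j|\lambda_j|\le\delta_0$.}
\end{equation}

At $q$ we use all the vectors of $\tau_1$ and $\tau_2$. For $a\in\tau_1$, let $\varphi_a\in\widetilde\pi\otimes\chi^{-1}$ be the cusp form with Whittaker function $\iota_1(a)\otimes\bigotimes_{p\ne q}W_p^\chi$. Define $F:[G]\to\tau_1$ by
\[
\varphi_a(g)=\langle a,F(g)\rangle.
\]
Then $F(gg')=\tau_1(g')^{-1}F(g)$ for $g'\in K$.

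As a representation of $K$, the component $I(\lambda)_q$ does not depend on $\lambda$. Fix an isometric embedding of $\tau_2$ into it. For $a'\in\tau_2$, let $\xi_{a'}$ be obtained from $\xi^\circ$ by replacing the unit vector $\xi_q^\circ$ with the image of $a'$. Thus $\|\xi_{a'}\|=\|\xi^\circ\|\,\|a'\|$.

\subsection{Unfolding the Period}

Let $\Phi^q=\otimes_{p\ne q}\Phi_p$. Define an Eisenstein series with values in $\Hom(\tau_1,\tau_2)$ by
\begin{equation}\label{Ts}
T_s(g)=\sum_{x\ne0}\Eis(g,\Phi^q\otimes\Phi_x,s)\,U_x=\int_0^\infty\Theta_X(g)\,X^{-ns}\,\frac{dX}X,
\end{equation}
where
\[
\Theta_X(g)=\sum_{x\ne0}\ \sum_{v\in\Q^n}(\Phi^q\otimes\Phi_x)(X^{-1}vg)\,U_x.
\]
It follows from \eqref{trivsum} below that the integral in \eqref{Ts} converges for every $s$. It defines an entire function of $s$, of moderate growth in $g$. For an orthonormal basis $(a'_j)$ of $\tau_2$, put
\begin{equation}\label{perioddef}
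\cP(s,\lambda)=\sum_{j=1}^d\int_{[G]}\big\langle T_s(g)F(g),\,a'_j\big\rangle\ E(\xi_{a'_j},\lambda)(g)\,dg.
\end{equation}

\begin{prop}\label{unfolded}
There is a number $c_q(\lambda)$ with $|c_q(\lambda)|\ge1$ such that, as meromorphic functions of $s$,
\[
\cP(s,\lambda)=c_q(\lambda)\,D\,d^{s-1}\,Z(s,\lambda)\prod_{j=1}^rL^S(s+\lambda_j,\ \pi\times\pi'\otimes\chi).
\]
\end{prop}

\begin{proof}
Take $\Pi_2=I(\lambda)_q$. Consider the isomorphism $\Pi_2\to\cW(\Pi_2)$ which sends $\xi_q^\circ$ to $W'_{q,\lambda}$. By Schur's lemma it multiplies all norms by $\|W'_{q,\lambda}\|$. This number is at least $1$, because $W'_{q,\lambda}=1$ on $M(\Z_q)$. Since $\tau_2$ occurs only once in $\Pi_2$, the isomorphism sends the image of $a'$ to $c_q(\lambda)\iota_2(a')$, with $|c_q(\lambda)|\ge1$. The Whittaker coefficient of $E(\xi_{a'},\lambda)$ is therefore \eqref{shah} with $W'_{q,\lambda}$ replaced by $c_q(\lambda)\iota_2(a')$.

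For an orthonormal basis $(a_i)$ of $\tau_1$ we have $F=\sum_i\overline{\varphi_{a_i}}\,a_i$. Hence
\[
\cP(s,\lambda)=\sum_{x\ne0}\sum_{i,j}\langle U_xa_i,a'_j\rangle\int_{[G]}E(\xi_{a'_j},\lambda)\ \overline{\varphi_{a_i}}\ \Eis(\cdot,\Phi^q\otimes\Phi_x,s).
\]
Apply \eqref{unfold} for $\re s\gg1$. By Lemma \ref{local}(2), the place $q$ contributes
\[
c_q(\lambda)\,\frac{d^{s-1}}{q^n-1}\sum_{x\ne0}\sum_{i,j}|\langle U_xa_i,a'_j\rangle|^2=c_q(\lambda)\,D\,d^{s-1}.
\]
The places in $S$ and the scalar in \eqref{shah} contribute $Z(s,\lambda)$. The other places give the stated $L$-functions, whose factors at $q$ equal $1$ since $\chi_q$ is ramified.
\end{proof}

\section{Estimation of the Period}\label{period}

This section is devoted to the following bound.

\begin{prop}\label{periodbd}
Uniformly for $\re s=1/2$, we have
\[
\int_{[G]}\|T_s(g)F(g)\|^2\,dg\ \ll\ d\,q^{\frac{n-1}2+\epsilon}.
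\]
\end{prop}

Every point of $[G]$ has a representative $g=g_\infty g_f$, where $g_f\in G(\widehat\Z)$ and $g_\infty$ lies in a fixed Siegel set. Thus $g_\infty$ is the product of $\diag(\ell_1,\dots,\ell_n)$, with $\ell_i>0$ and $\prod\ell_i=1$, and an element of a fixed compact set on the right. Consequently
\[
|vg_\infty|\asymp\max_i|v_i|\,\ell_i,\qquad|g_\infty^{-1}w|\asymp\max_i|w_i|/\ell_i.
\]
Define the height $h=h(g)=\max_i\max(\ell_i,\ell_i^{-1})\ge1$. The function $\|\Theta_XF\|$ is right $K$-invariant. We therefore write all integrands at representatives with $g_q=1$. Integer vectors occurring as subscripts of $U,V,Q,Q'$ are reduced modulo $q$.

\subsection{Mass Estimates}

\begin{lem}\label{mass}
For fixed $\sigma>1$, we have $\int_{[G]}h^{n\sigma}\|F\|^2\ll_\sigma d^\sigma$ and
\[
\int_{[G]}\Bigg(\sum_{v\in\Z^n-q\Z^n}\frac{\|F-Q_vF\|^2}{|vg_\infty|^{n\sigma}}+\sum_{w\in\Z^n-q\Z^n}\frac{\|F-Q'_wF\|^2}{|g_\infty^{-1}w|^{n\sigma}}\Bigg)\,dg\ \ll_\sigma\ \frac{d^\sigma}q.
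\]
\end{lem}

\begin{proof}
Let $\Phi$ be the Gaussian at $\infty$, the function $\Phi_x$ at $q$, and the characteristic function of $\Z_p^n$ elsewhere. Then $\Eis(g,\Phi,\sigma)$ is a fixed positive multiple of the sum of $|vg_\infty|^{-n\sigma}$ over the $v\in\Z^n$ with $vg_q\equiv x\pmod q$.

Apply \eqref{unfold} with $E=\varphi=\varphi_a$. The local integrals at $p\ne q$ do not depend on $\chi$. Outside $S$ they equal $L(\sigma,\pi_p\times\widetilde\pi_p)\ge1$. Their product is therefore $O_\sigma(1)$. By Lemma \ref{local}(1),
\[
\int_{[G]}|\varphi_a|^2\,\Eis(\cdot,\Phi,\sigma)\ \ll_\sigma\ q^{-n}\,d^{\sigma-1}\,\|a\|^2.
\]
Sum this over an orthonormal basis of $\ker Q_x$, and then over $x$. The resulting integrand is right $K$-invariant. Since $\dim\ker Q_x=d-D\ll d/q$, we obtain the bound for the sum over $v$. Using a basis of $\tau_1$ instead, we obtain
\begin{equation}\label{fullmass}
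\int_{[G]}\|F\|^2\sum_{v\in\Z^n-q\Z^n}|vg_\infty|^{-n\sigma}\,dg\ \ll_\sigma\ d^\sigma.
\end{equation}

For the sums over $w$, apply the same argument to the cusp forms $\varphi_a({}^tg^{-1})$, and then change variables $g\mapsto{}^tg^{-1}$. Their local Whittaker functions, for the inverse character, are $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. At $q$ these are again $K(q)$-fixed, and $\|\widetilde W\|=\|W\|$. To check the last equality we may remove the twist by $\chi_q$. Both sides are then invariant norms on an unramified representation. They agree on the normalized spherical vector, for which $\widetilde W=\overline W$.

Finally, the bound involving $h$ follows from \eqref{fullmass} and its analogue for $w$, on keeping only the standard basis vectors.
\end{proof}

\subsection{Poisson Summation}

Put $Y=q/X$. For $v\in\Z^n$ and $x\in k^n$, let
\[
\beta(v)=\Phi_\infty(vg_\infty/X)\prod_{p\ne q,\infty}\Phi_p(vg_p),\qquad b(x)=\sum_{v\equiv x\,(q)}\beta(v).
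\]
Then $\Theta_X(g)=\sum_xb(x)U_x$. The product over $p$ is periodic in $v$ modulo a fixed integer $q_0$ coprime to $q$. Write it as $\sum_{z\bmod q_0}c(z)\,e(vz/q_0)$, where $|c(z)|\le1$. Poisson summation gives
\[
\widehat b(y)=q^{-n/2}X^n\,b'(y),\qquad b'(y)=\sum_{w\equiv q_0y\,(q)}\beta'(w),\qquad\beta'(w)=c(-\overline qw)\,\widehat\Phi_\infty\Big(\frac{g_\infty^{-1}w}{q_0Y}\Big),
\]
where $q\overline q\equiv1\pmod{q_0}$. For every fixed $B>0$, we have
\begin{equation}\label{decay}
\beta(v)\ll_B\Big(1+\frac{|vg_\infty|}X\Big)^{-B},\qquad\beta'(w)\ll_B\Big(1+\frac{|g_\infty^{-1}w|}Y\Big)^{-B}.
\end{equation}

By Lemma \ref{FE} and the triangle inequality, the operator norm of $\Theta_X$ satisfies
\begin{equation}\label{trivsum}
X^{-n/2}\|\Theta_X\|\le\min\Big\{X^{-n/2}\sum_{v\ne0}|\beta(v)|,\ \ Y^{-n/2}\sum_{w\ne0}|\beta'(w)|\Big\}.
\end{equation}
We also apply Corollary \ref{keyineq}, together with $\|a\|\,\|a-Qa\|\le q^{-1/2}\|a\|^2+q^{1/2}\|a-Qa\|^2$. This gives
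\begin{align}
X^{-n}\|\Theta_XF\|^2\ \ll\ &q^{\frac{n-1}2}\min\Big\{\frac{\cC(b)}{X^n},\frac{\cC(b')}{Y^n}\Big\}\|F\|^2\notag\\
&+q^{-n/2}\sum_{v,w\not\equiv0\,(q)}|\beta(v)\beta'(w)|\,\big(\mathbf 1_{q\mid vw}+q^{-1/2}\big)\|F\|^2\label{three}\\
&+q^{\frac{1-n}2}\sum_{v,w\not\equiv0\,(q)}|\beta(v)\beta'(w)|\,\big(\|F-Q_vF\|^2+\|F-Q'_wF\|^2\big).\notag
\end{align}

We shall prove that, for all $X>0$,
\begin{equation}\label{target}
\int_{[G]}X^{-n}\|\Theta_XF\|^2\ \ll\ d\,q^{\frac{n-1}2+\epsilon}.
\end{equation}
We use only \eqref{decay}--\eqref{three} and Lemma \ref{mass}. These are symmetric under the exchange of $(v,X,\beta,Q,\ell_i)$ with $(w,Y,\beta',Q',\ell_i^{-1})$. So we may assume that $X\le\sqrt q\le Y$.

\subsection{The Trivial Range}

Suppose first that $X^n\le q^{(n-1)/2}$ or $h^n\ge q^{1/2}$. Put $\Sigma=\sum_{v\ne0}|\beta(v)|$, and let $j$ be the number of indices $i$ with $\ell_i\le X$. By \eqref{decay},
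\begin{equation}\label{Sigma}
\Sigma\ \ll\ \prod_{\ell_i\le X}\frac X{\ell_i}\qquad\text{and}\qquad\Sigma\ \ll\ \Big(\frac X{\min_i\ell_i}\Big)^{n+1}.
\end{equation}
There are three cases.
\begin{itemize}
\item If $j\le n/2$, then $\Sigma^2\ll(X/\min_i\ell_i)^n\le X^nh^n$. Here we use the second bound of \eqref{Sigma} when $j=0$, and the first otherwise.
\item If $n/2<j<n$, then $\Sigma^2\ll X^{2j}\prod_{\ell_i>X}\ell_i^2\le X^nq^{(n-2)/2}h^n$.
\item If $j=n$, then $\Sigma^2\ll X^{2n}$.
\end{itemize}
By \eqref{trivsum} and our assumption, it follows that
\[
X^{-n}\|\Theta_X\|^2\ \ll\ X^n+q^{\frac{n-2}2}h^n\ \ll\ q^{\frac{n-1}2}h^n.
\]
By Lemma \ref{mass} with $\sigma=1+\epsilon$, this range contributes acceptably to \eqref{target}.

\subsection{The Main Range}

Now suppose that $X^n>q^{(n-1)/2}$ and $h^n<q^{1/2}$. Put $X_i=q^\epsilon X/\ell_i$ and $Y_i=q^\epsilon Y\ell_i$. Then
\[
1\le X_i\le q^{2/3+\epsilon}<q/2\qquad\text{and}\qquad Y_i\ge\sqrt q/h\ge1.
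\]
By \eqref{decay}, we may restrict $\beta$ and $\beta'$ in \eqref{three} to the boxes $|v_i|\le X_i$ and $|w_i|\le Y_i$, at the cost of $O(\|F\|^2)$. These boxes contain $O(q^\epsilon X^n)$ and $O(q^\epsilon Y^n)$ points respectively. Note that $X^nY^n=q^n$. We treat the three lines of \eqref{three} in turn.

\emph{First line.} To bound $\cC(b)$, we count the triples $(v,v',z)$ with $v,v'$ in the box, $z\in k^\times$ and $v'\equiv zv\pmod q$. Those with $v=0$ number $q-1$, which is at most $X^n$ because $n\ge3$.

Suppose that $v_i\ne0$, and fix an index $j\ne i$. Then $v'_i\ne0$, and $(v',z)$ is determined by $(v,v'_i)$. Moreover,
\[
v_iv'_j-v_jv'_i=lq\qquad\text{for some integer $l$ with }|l|\le2X_iX_j/q.
\]
If $v_j=0$, there are $O(X_i^2)$ choices for $(v_i,v'_i)$. If $v_j\ne0$, then by the divisor bound $(v_i,v'_j,l)$ leaves $O(q^\epsilon)$ choices for $(v_j,v'_i)$. The other coordinates of $v$ can be chosen in $O(q^\epsilon X^n/(X_iX_j))$ ways. Altogether,
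\[
\frac{\cC(b)}{X^n}\ \ll\ q^\epsilon\max_{i\ne j}\Big(1+\frac{X_iX_j}q+\frac{X_i}{X_j}\Big)\ \ll\ q^\epsilon h^2.
\]

\emph{Second line.} Suppose that $v_i\ne0$. The condition $q\mid vw$ determines $w_i$ modulo $q$ in terms of the other coordinates of $w$. So it holds for a proportion $O(q^{-1}+Y_i^{-1})=O(q^{-1/2}h)$ of the $w$ in the box. The second line is therefore $\ll q^{(n-1)/2+\epsilon}h\|F\|^2$.

\emph{Third line.} In each of the two terms, we sum trivially over the variable that does not occur in the projection. For the other variable, \eqref{decay} with $B=n\sigma$ and $\sigma=1+\epsilon$ gives
\[
X^{-n}\beta(v)\ll q^\epsilon|vg_\infty|^{-n\sigma},\qquad Y^{-n}\beta'(w)\ll q^\epsilon|g_\infty^{-1}w|^{-n\sigma},
\]
because $X,Y\le q$. The third line is thus at most $O(q^{(n+1)/2+\epsilon})$ times the second integrand of Lemma \ref{mass}.

By Lemma \ref{mass}, each of the three lines integrates to $O(d\,q^{(n-1)/2+\epsilon})$. This proves \eqref{target}.

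\subsection{Proof of Proposition \ref{periodbd}}

Combine \eqref{trivsum}, the second bound of \eqref{Sigma} and its analogue for $w$. By Lemma \ref{mass} with $n\sigma=2n+2$, we get
\[
\int_{[G]}X^{-n}\|\Theta_XF\|^2\ \ll\ d^3\min(X,Y)^{n+2}.
\]
Now apply Minkowski's inequality to \eqref{Ts}. We use the last bound where $\min(X,Y)<1/d$, and \eqref{target} elsewhere. The latter range has measure $O(\log q)$ for $dX/X$, and the proposition follows. \qed

\section{From the Period to the $L$-value (Proof of Theorem \ref{main})}\label{conclusion}

Write $L(s)=L(s,\pi\times\pi'\otimes\chi)$, and let $I=[t-\delta_0/2,\ t+\delta_0/2]$.

\subsection{Step 1: A Bound on Average}

Let $\re s=1/2$. Apply the Cauchy--Schwarz inequality to the sum in \eqref{perioddef}, and then apply \eqref{bessel} to each term. With Proposition \ref{periodbd}, we obtain
\[
\int|\cP(s,\lambda)|^2\,|d\lambda|\ \ll\ d\int_{[G]}\|T_sF\|^2\ \ll\ d^2\,q^{\frac{n-1}2+\epsilon}.
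\]
In Proposition \ref{unfolded} we have $|c_q(\lambda)Dd^{s-1}|^2\gg d$. Integrate over $s\in1/2+iI$, and use the linear coordinates $t_j$ defined by $s+\lambda_j=1/2+it_j$. This gives
\begin{equation}\label{avg}
\int_{I^r}|Z(s,\lambda)|^2\prod_{j=1}^r\big|L^S(\tfrac12+it_j)\big|^2\,dt_1\cdots dt_r\ \ll\ d\,q^{\frac{n-1}2+\epsilon}=q^{\frac{n^2-1}2+\epsilon}.
\end{equation}
By \eqref{nonzero}, the fixed function $Z$ is non-zero almost everywhere on $I^r$.

\subsection{Step 2: Large Values Persist}

The representation $\pi'\otimes\chi$ is ramified at $q$, whereas $\widetilde\pi$ is not. Hence $L(s)$ is entire. By the convexity bound, $L(s)\ll q^{O(1)}$ on the disc of radius $2$ about $1/2+it$. Truncating its Taylor series, we find a polynomial $\mathcal L$ of degree $O(\log q)$ such that
\[
\big|L(\tfrac12+it')-\mathcal L(t')\big|\le1\qquad(t'\in I).
\]
Put $\mathcal M=\max_I|\mathcal L|$. We may assume that $\mathcal M\ge2q^\epsilon$.

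We use the Remez inequality \cite[\S5.1]{BE95}. It states that if $I'\subset I$ is measurable and $|I-I'|\le\eta|I|$ with $0<\eta\le1/2$, then
\[
\mathcal M\ \le\ \exp\big(O(\sqrt\eta\,\deg\mathcal L)\big)\,\sup_{I'}|\mathcal L|.
\]
Choose $\eta>0$, independent of $q$, so that the exponential factor is less than $q^\epsilon$. Then $|\mathcal L|\ge q^{-\epsilon}\mathcal M$ on a subset of $I$ of measure at least $\eta|I|$.

The quotient $L^S(1/2+it')/L(1/2+it')$ is a product of $O(1)$ factors $1-zp^{-it'}$, where $p\in S$ is finite and $z\in\C$. Uniformly in $z$, such a factor has modulus less than $\eta'$ only on a subset of $I$ of measure $O(\eta')$. Take $\eta'$ small in terms of $\eta$. We obtain a set $I_1\subset I$ with $|I_1|\ge\eta|I|/2$ on which
\[
\big|L^S(\tfrac12+it')\big|\ \gg\ q^{-\epsilon}\mathcal M.
\]

\subsection{Step 3: Conclusion}

Since $Z\ne0$ almost everywhere, the integral of $|Z|^2$ over any subset of $I^r$ of measure at least $(\eta|I|/2)^r$ is bounded below by a positive constant. This constant is independent of $q$ and $\chi$. Restricting \eqref{avg} to $I_1^r$, we deduce that
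\[
\mathcal M^{2r}\ \ll\ q^{\frac{n^2-1}2+\epsilon}.
\]
As $r=n/m$, we have $(n^2-1)/(4r)=mn/4-m/(4n)$. This proves \eqref{mainbd}, and with it Theorem \ref{main} and Corollary \ref{maincor}. \qed

\begin{thebibliography}{GHLN24}

\bibitem[Be84]{Be84} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984, 50--102.

\bibitem[BR10]{BR10} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[Be26]{Be26} F. Berta, \emph{Subconvexity problem on $GL_3$ over number fields: the twist aspect}, arXiv:2602.20095.

\bibitem[Bl12a]{Bl12a} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $GL(n)$}, Geom. Funct. Anal. 22 (2012).

\bibitem[Bl12b]{Bl12b} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $GL(3)$}, Amer. J. Math. 134 (2012).

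\bibitem[BH08]{BH08} V. Blomer and G. Harcos, \emph{Hybrid bounds for twisted $L$-functions}, J. Reine Angew. Math. 621 (2008).

\bibitem[BJN23]{BJN23} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023).

\bibitem[BE95]{BE95} P. Borwein and T. Erd\'elyi, \emph{Polynomials and polynomial inequalities}, Grad. Texts in Math. 161, Springer, 1995.

\bibitem[Bu63]{Bu63} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. 13 (1963).

\bibitem[By96]{By96} V. A. Bykovski\u{\i}, \emph{A trace formula for the scalar product of Hecke series and its applications}, Zap. Nauchn. Sem. POMI 226 (1996).

\bibitem[Co04]{Co04} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $GL_n$}, Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

\bibitem[CI00]{CI00} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).

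\bibitem[De80]{De80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DJN26]{DJN26} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

\bibitem[DFI93]{DFI93} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993).

\bibitem[GHLN24]{GHLN24} S. Ganguly, P. Humphries, Y. Lin and R. Nunes, \emph{Strong hybrid subconvexity for twisted selfdual $GL_3$ $L$-functions}, preprint (2024).

\bibitem[Ge70]{Ge70} S. I. Gelfand, \emph{Representations of the full linear group over a finite field}, Mat. Sb. 83 (1970).

\bibitem[HoN18]{HoN18} R. Holowinsky and P. D. Nelson, \emph{Subconvex bounds on $GL_3$ via degeneration to frequency zero}, Math. Ann. 372 (2018).

\bibitem[HN23]{HN23} Y. Hu and P. D. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.

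\bibitem[HN25]{HN25} Y. Hu and P. D. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, preprint (2025).

\bibitem[JS81]{JS81} H. Jacquet and J. A. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. 103 (1981).

\bibitem[Ja22]{Ja22} S. Jana, \emph{The second moment of $GL(n)\times GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022).

\bibitem[Ka88]{Ka88} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116, Princeton Univ. Press, 1988.

\bibitem[Ma23]{Ma23} S. Marshall, \emph{Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem[MV10]{MV10} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

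\bibitem[Mu15]{Mu15} R. Munshi, \emph{The circle method and bounds for $L$-functions IV: Subconvexity for twists of $GL(3)$ $L$-functions}, Ann. of Math. 182 (2015).

\bibitem[Ne21]{Ne21} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[Pe96]{Pe96} A. Peres, \emph{Separability criterion for density matrices}, Phys. Rev. Lett. 77 (1996).

\bibitem[PY20]{PY20} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. 192 (2020).

\bibitem[Sh10]{Sh10} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc. Colloq. Publ. 58, 2010.

\bibitem[Sh22]{Sh22} P. Sharma, \emph{Subconvexity for $GL(3)\times GL(2)$ twists}, with an appendix by W. Sawin, Adv. Math. 404 (2022).

\bibitem[SZ23]{SZ23} D. Soudry and E. Zelingher, \emph{On gamma factors for representations of finite general linear groups}, Essent. Number Theory 2 (2023); arXiv:2301.04964.

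\bibitem[YZ21]{YZ21} R. Ye and E. Zelingher, \emph{Epsilon factors of representations of finite general linear groups}, J. Number Theory 221 (2021).

\bibitem[Ze23]{Ze23} E. Zelingher, \emph{On values of the Bessel function for generic representations of finite general linear groups}, Adv. Math. 434 (2023); arXiv:2211.03678.

\end{thebibliography}

\end{document}
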